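\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\br}{\bar\rho}
\newcommand{\hr}{\hat\rho}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Sharp propagation of chaos up to blow-up]{Sharp Propagation of Chaos for Logarithmic Kernels of Arbitrary Strength:\\ the Patlak--Keller--Segel Model up to Blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

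\begin{abstract}
We derive the Patlak--Keller--Segel equation from its particle system, without cut-off and for every strength of the attraction, on any time interval where the limit is regular. The critical and supercritical regimes are included, on the torus and in the whole space. The law of $k$ particles out of $N$ converges at the optimal rate $k/N$ in total variation. After conditioning on an event of probability $1-O(e^{-cN})$, it converges at the optimal rate $k^2/N^2$ in relative entropy. On the torus, no conditioning is needed in the subcritical regime. The proof stops the particles before they form a macroscopic cluster and propagates an $L^p$ norm relative to a modulated Gibbs measure. A general inequality for exchangeable laws then turns this global bound into sharp local ones.

\medskip
\noindent{\bf R\'esum\'e.} Nous obtenons la propagation du chaos, au taux optimal $k/N$, pour le syst\`eme de particules de Patlak--Keller--Segel, quelle que soit l'intensit\'e de l'attraction et tant que la solution limite reste r\'eguli\`ere.
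\end{abstract}
\maketitle

\section*{Version fran\c{c}aise abr\'eg\'ee}
Les estimations de Bresch, Jabin et Wang pour le potentiel $\lambda\log|x|$ demandent que $\lambda$ soit sous-critique et donnent un taux $k^{1/2}N^{-\theta}$. Le Th\'eor\`eme~\ref{thm:PKS} supprime la condition sur $\lambda$ et donne le taux $k/N$, qui est optimal. Le Th\'eor\`eme~\ref{thm:main} traite tout potentiel pair dont le gradient est major\'e par $A(1+1/|x|)$. On arr\^ete le syst\`eme d\`es qu'une petite boule contient une fraction fix\'ee des particules, puis on estime une norme $L^{p(t)}$ de sa loi. Cette norme contr\^ole \`a la fois la probabilit\'e d'arr\^et et les corr\'elations.

\section{Introduction}

Let $\X$ be the torus $\Pi^d$ or the whole space $\R^d$, with $d\ge1$, and let $\sigma>0$. We are interested in the behavior for large $N$ of
\begin{equation}\label{sys}
dX_i=-\frac1N\sum_{j\ne i}\nabla V(X_i-X_j)\,dt+\sqrt{2\sigma}\,dB_i,\qquad i=1,\dots,N,
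\end{equation}
driven by independent Brownian motions $B_i$. The model case is the attractive potential
\begin{equation}\label{log}
V(x)=\lambda\log|x|+V_e(x),\qquad\lambda>0,
\end{equation}
where $V_e=0$ on $\R^d$ and $V_e$ is an even smooth periodizing correction on $\Pi^d$. The expected limit is
\begin{equation}\label{MF}
\partial_t\br=\sigma\Delta\br+\dv(\br\,\nabla V\star\br),\qquad \br(0)=\br^0 .
\end{equation}
For $d=2$ this is the Patlak--Keller--Segel equation. Its critical parameter is $\lambda=4\sigma$, and above that value solutions in the plane with a finite second moment blow up in finite time \cite{BDP}. In dimension $d$ the corresponding threshold is $2d\sigma$.

Bresch, Jabin and Wang \cite{BJW19} proved on the torus that the marginals of \eqref{sys} converge in $L^1$ at a rate $k^{1/2}N^{-\theta}$, for $\lambda<2\sigma$ if $d=2$. They later reached all $\lambda<2d\sigma$ \cite{BJW23}, and Chodron de Courcel, Rosenzweig and Serfaty \cite{CRS} made the estimate uniform in time for small enough $\lambda$. In the plane, convergence of the empirical measure along subsequences is due to Fournier and Jourdain \cite{FJ} for small $\lambda$, and to Tardy \cite{Ta1} for $\lambda\le4\sigma$. For $\lambda>4\sigma$ the particle system itself explodes in finite time \cite{FT}. In that regime we only know of convergence results for smoothed interactions, such as \cite{ORT}.

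Since the particles may collide or collapse, we first specify the solution of \eqref{sys}. Set
\[
G_N(X)=\exp\Big(-\frac1{2N\sigma}\sum_{i\ne j}V(x_i-x_j)\Big),\qquad X=(x_1,\dots,x_N),
\]
and let $\Omega_N$ be the open set of points near which $G_N$ is integrable. The weight $G_N$ is continuous and positive off the collision set, which is closed and negligible. Hence the form $\sigma\int|\nabla f|^2G_N$ on $C_c^\infty(\Omega_N)$ is closable in $L^2(G_N)$. By \emph{the particle system} we mean the diffusion $X_t$ associated with its closure \cite{FOT}, and $\zeta_N$ denotes its lifetime.

For smooth $V$ this is the usual solution of \eqref{sys}. In the planar case it is the process of \cite{CP,FT}. Under mild conditions on $(N,\lambda/\sigma)$, Tardy \cite{Ta2} has identified it with the unique solution in law of \eqref{sys}, suitably interpreted. Limits of regularized systems are also covered below, see Remark~\ref{rem:reg}.

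Let $\rho_N(t)$ be the density of $X_t$ on $\{t<\zeta_N\}$, let $\rho_{N,k}$ be its marginal in $(x_1,\dots,x_k)$, and put $\br_N=\br^{\otimes N}$. We write $H(\rho\,|\,\nu)=\int\rho\log(\rho/\nu)$. The limit $\br$ is a positive probability density solving \eqref{MF}, with
\begin{equation}\label{Hrho}
\nabla\log\br\in L^\infty(0,T;W^{1,\infty}(\X)).
\end{equation}
On the torus this is exactly the assumption of \cite[Theorem 1.1]{BJW19}, namely $\br\in L^\infty(0,T;W^{2,\infty})$ and $\inf\br>0$. It holds for every $T$ below the blow-up time if all derivatives of $\log\br^0$ of positive order are bounded. Indeed $\br/\br^0$ then solves a linear parabolic equation with smooth bounded coefficients and initial value $1$. Examples are all smooth positive data on $\Pi^d$, and the dilates of $c(1+|x|^2)^{-3}$ on $\R^2$.

\begin{theorem}\label{thm:PKS}
Let $V$ be given by \eqref{log} with any $\lambda>0$. Let $\br$ solve \eqref{MF} and satisfy \eqref{Hrho}, and let $\rho_N(0)=\br_N(0)$. There are $C,c>0$ such that for all large $N$, all $1\le k\le N$ and all $t\le T$,
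\[
\PP(\zeta_N\le T)\le Ce^{-cN},\qquad
\|\rho_{N,k}(t)-\br(t)^{\otimes k}\|_{L^1}\le C\,\frac kN .
\]
Moreover the law $\hr_N(t)$ of $X_t$, conditioned on an event of probability at least $1-Ce^{-cN}$, satisfies
\[
H(\hr_{N,k}(t)\,|\,\br(t)^{\otimes k})\le C\,\frac{k^2}{N^2}.
\]
If $\X=\Pi^d$ and $\lambda<2d\sigma$, the last bound holds for $\rho_N$ itself.
\end{theorem}

This is a special case of Theorem~\ref{thm:main}, which requires neither a sign nor a smallness condition on $V$. Both rates are attained (Proposition~\ref{prop:sharp}). To our knowledge the convergence is new in the supercritical regime, and the rates are new in every regime.

Section~\ref{sec:func} introduces the stopped system and the functional that we propagate. Section~\ref{sec:tools} contains the estimates. Section~\ref{sec:gen} gives the general theorem and its optimality, and lists what is left open.

\section{A weighted $L^p$ functional}\label{sec:func}

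Our approach draws on two lines of work.

\begin{itemize}
\item[I)] The modulated free energy of \cite{BJW19,BJW23} merges the relative entropy of \cite{JW} with the modulated energy of \cite{Se}. It is essentially the entropy of $\rho_N$ relative to a modulated Gibbs measure \cite{RS}. We borrow from \cite{BJW19} this weight, the removal of the long-range part of $V$ from it, and the cancellation it produces. Uniform bounds on the associated partition function were obtained for repulsive potentials in \cite{DG,DGR1,WZ}, and for the subcritical attractive gas with uniform background in \cite{DGR2}. Such bounds lead at best to $H(\rho_N\,|\,\br_N)=O(1)$, and so by subadditivity to the rate $\sqrt{k/N}$. For $\lambda>2d\sigma$ the partition function is infinite.

\smallskip
\item[II)] The rate $k^2/N^2$ was discovered by Lacker \cite{La} for regular kernels, using a hierarchy of entropies. Later results cover the $\chi^2$ distance \cite{HR}, R\'enyi divergences at equilibrium \cite{Zh}, some $W^{-1,\infty}$ kernels \cite{Wa}, and a Keller--Segel system in which a memory term smooths the force \cite{YG}. These results do not apply to \eqref{log}, whose force is not square integrable for $d=2$ and has a measure as its divergence.
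\end{itemize}

We replace the entropy in I) by an $L^p$ norm with $p>1$. This gives exponential concentration, so the system can be stopped at negligible cost before the attraction becomes dangerous. It also controls correlations well enough to do without the hierarchy in II).

From now on $V$ is any potential such that
\begin{equation}\label{HV}
V(-x)=V(x),\qquad V\in C^1(\X\setminus\{0\}),\qquad|\nabla V(x)|\le A\Big(1+\frac1{|x|}\Big).
\end{equation}
In the proofs we rescale time so that $\sigma=1$. We also add a constant to $V$ so that $|V(x)|\le A'\log(1/|x|)$ for $|x|\le1/4$, where $A'\ge1$ depends only on $A$ and $d$. Constants $C,c>0$ may change from line to line and never depend on $N$, $k$ or $t\in[0,T]$.

Let $\vartheta$ be a smooth even cut-off with values in $[0,1]$, equal to $1$ on $B(0,1/2)$ and supported in $B(0,1)$. For a small radius $\eta$, which is fixed in Lemma~\ref{lem:mom}, set
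\[
W=V\,\vartheta(\cdot/\eta),\qquad U=V-W,\qquad \delta=\frac1{32A'} .
\]
Then $|\nabla W|\le C/|x|$, while $\nabla U$ is bounded and vanishes near $0$. For $d=1$, convolutions with $\nabla V$ and $\nabla W$ are principal values.

By \eqref{Hrho}, $\br$ is bounded and $|\nabla\br|+|\nabla^2\br|\le C\br$. It follows that
\[
u=\nabla\log\br+\nabla V\star\br
\]
is bounded and Lipschitz in $x$, uniformly in time. Equation \eqref{MF} reads $\partial_t\br=\dv(\br u)$. In particular $\log\br$ is Lipschitz in $(t,x)$, and $C^{-1}\br^0\le\br(t)\le C\br^0$.

The system is stopped when it leaves the open set
\[
D=\{X\in\X^N:\ \text{every closed ball of radius $\eta$ contains fewer than $\delta N$ of the }x_i\}.
\]
Let $\tau\le\zeta_N$ be the exit time from $D$. Let $\rho^D(t)$ be the density of $X_t$ on $\{t<\tau\}$, and let $\hr_N(t)=\rho^D(t)/\PP(\tau>t)$.

For a symmetric kernel $J(x,y)$, write $\bar J(x)=\int J(x,y)\br(y)\,dy$ and
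\[
\cQ[J](X)=\frac1N\sum_{i\ne j}J(x_i,x_j)-2\sum_i\bar J(x_i)+N\int\bar J\,\br .
\]
This is $N$ times the off-diagonal integral of $J$ against $(\mu_N-\br)^{\otimes2}$, where $\mu_N=\frac1N\sum_i\delta_{x_i}$. The modulated Gibbs weight is
\[
M=\br_N\,e^{-\cW},\qquad \cW=\tfrac12\cQ[W(x-y)] .
\]
We have $M=G_Ne^{\Lambda}$ with
\[
\Lambda=\sum_i(\log\br+W\star\br)(x_i)+\frac1{2N}\sum_{i\ne j}U(x_i-x_j)-\frac N2\int\br\;W\star\br .
\]
The function $\Lambda$ is Lipschitz in $(t,X)$, and
\begin{equation}\label{gradL}
\nabla_i\Lambda=u(x_i)+b_i,\qquad b_i=\nabla U\star(\mu_N-\br)(x_i).
\end{equation}
We write $\mathbf u=(u(x_i))_i$ and $\mathbf b=(b_i)_i$.

Lemma~\ref{lem:mom}, whose proof does not involve the particle dynamics, shows that $\int_DM<\infty$. Hence $D\subset\Omega_N$. For an open set $O\subset D$, let $H^1_0(O)$ be the closure of $C_c^\infty(O)$ for the norm $(\int(f^2+|\nabla f|^2)G_N)^{1/2}$, and let $P_t^O$ be the associated symmetric sub-Markov semigroup. The process killed on leaving $O$ has density $G_N\,P^O_t(\rho_N(0)/G_N)$ \cite[Section 4.4]{FOT}.

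\begin{lemma}\label{lem:ibp}
{\rm(a)} Let $Z$ be a locally Lipschitz vector field on $\X^N$ such that $Z_i=Z_j$ wherever $x_i=x_j$. Then, in the sense of distributions on $D$,
\[
\dv(G_NZ)=G_N\Big(\dv Z-\frac1N\sum_{i<j}\nabla V(x_i-x_j)\cdot(Z_i-Z_j)\Big),
\]
and the bracket is locally bounded.

{\rm(b)} Let $F$ be smooth, symmetric in the particles and supported in $D$, and bounded together with its first and second derivatives. Then $LF=G_N^{-1}\dv(G_N\nabla F)$ is bounded, and
\begin{equation}\label{weak}
\int F\rho^D(t)=\int F\rho_N(0)+\int_0^t\!\!\int LF\,\rho^D(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Locally $|Z_i-Z_j|\le C|x_i-x_j|$, so the bracket is locally bounded, and the identity holds off the collision set. Multiply a test function by $\prod_{i<j}(1-\vartheta((x_i-x_j)/\eps))$. The derivative of this product along $Z$ is locally bounded uniformly in $\eps$, and it tends to $0$ almost everywhere. Dominated convergence gives (a).

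By symmetry of $F$, part (a) applies to $Z=\nabla F$, and $LF$ is bounded. If $F$ has compact support, it therefore lies in the domain of the generator of $P^D_t$, and \eqref{weak} follows. In general, apply this to $F\prod_i\vartheta(x_i/\ell)$ and let $\ell\to\infty$.
\end{proof}

The following inequality is the $L^p$ counterpart of the free energy inequality of \cite{BJW19}. Killing the process creates no boundary term.

\begin{proposition}\label{prop:evol}
Let $O\subset D$ be open and bounded. Let $g_0\ge0$ be bounded, and set $g=P_t^Og_0$ and $f=gG_N/M$. Let $p\in C^1([0,T];(1,2])$. Then $Y(t)=\int_Of^{p(t)}M$ is continuous on $[0,T]$ and locally Lipschitz on $(0,T]$. For almost every $t$,
\[
\dot Y\le\dot p\int_Of^p\log f\;M+(p-1)\int_Of^p\,\Psi\,M,
\]
where
\[
\Psi=\tfrac12|\mathbf b|^2-\tfrac12\cQ[J_u],\qquad J_u(x,y)=\nabla W(x-y)\cdot(u(x)-u(y)).
\]
\end{proposition}

\begin{proof}
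The function $g$ is bounded and nonnegative. It is continuous in $L^2(G_N)$ for $t\ge0$ and $C^1$ for $t>0$, and $g(t)\in H_0^1(O)$ for $t>0$. Since $Y=\int g^pe^{(1-p)\Lambda}G_N$, the stated regularity follows, and
\[
\dot Y=\dot p\int f^p\log f\,M+p\int f^{p-1}\,\partial_tg\;G_N-(p-1)\int f^p\,\partial_tM .
\]

Put $\phi_\eps(z)=(z+\eps)^{p-1}-\eps^{p-1}$ and $\psi_\eps(z)=\int_0^zs\,\phi_\eps'(s)\,ds$. Since $f=ge^{-\Lambda}$ is bounded and lies in $H^1_0(O)$, both $\phi_\eps(f)$ and $\psi_\eps(f)$ lie in $H^1_0(O)$. By \eqref{gradL},
\begin{align*}
\int\phi_\eps(f)\,\partial_tg\;G_N&=-\int\phi_\eps'(f)\big(|\nabla f|^2+f\,\nabla f\cdot(\mathbf u+\mathbf b)\big)M\\
&\le\frac14\int\phi_\eps'(f)f^2|\mathbf b|^2M+\int\psi_\eps(f)\dv(\mathbf uM).
\end{align*}
Here we used Young's inequality, and Lemma~\ref{lem:ibp}(a) with $Z=e^\Lambda\mathbf u$. Letting $\eps\to0$ gives
\[
p\int f^{p-1}\,\partial_tg\;G_N\le(p-1)\int f^p\Big(\frac p4|\mathbf b|^2M+\dv(\mathbf uM)\Big).
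\]

It remains to compute $\dv(\mathbf uM)-\partial_tM$. Since $\partial_t\br_N=\dv(\mathbf u\br_N)$, it equals $M(\partial_t-\mathbf u\cdot\nabla)\cW$. Now
\[
\bar J_u=u\cdot\nabla W\star\br-W\star\dv(\br u),\qquad\int\bar J_u\,\br=-2\int\br\;W\star\dv(\br u).
\]
Therefore
\[
(\partial_t-\mathbf u\cdot\nabla)\cW=-\frac1{2N}\sum_{i\ne j}J_u(x_i,x_j)+\sum_i\bar J_u(x_i)-\frac N2\int\bar J_u\,\br=-\frac12\cQ[J_u].\qedhere
\]
\end{proof}

Three tasks remain.
\begin{itemize}
\item Bound exponential moments of $\cW$ and $\Psi$ on $D$. This yields a uniform $L^p$ estimate and shows that stopping is unlikely.
\item Show that such an estimate controls every marginal in terms of the first one.
\item Estimate the first marginal.
\end{itemize}

\section{The main tools}\label{sec:tools}

\subsection{Exponential moments away from clusters}

Two ideas are used here: small local particle counts make the singular part perturbative, and a random splitting of the indices decouples the sum. Both appear in \cite{DGR2} for the uniform background. For bounded kernels, the next lemma is a form of \cite[Theorem 4]{JW}.

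Set $J^\circ(x,y)=J(x,y)-\bar J(x)-\bar J(y)+\int\bar J\br$. A direct computation gives
\begin{equation}\label{center}
\Big|\cQ[J]-\frac1N\sum_{i\ne j}J^\circ(x_i,x_j)\Big|\le3\|\bar J\|_{L^\infty}.
\end{equation}

\begin{lemma}\label{lem:dec}
Let $\kappa=\sup_x\|J^\circ(x,\cdot)\|_{L^4(\br)}$. Let $\mathcal A\subset\X^N$ be a Borel set such that
\[
\int\exp\Big(\frac8N\sum_i|J^\circ(x_i,y)|\Big)\br(y)\,dy\le\beta\qquad\text{for all }X\in\mathcal A .
\]
If $\sqrt\beta\,\kappa^2\le10^{-3}$, then
\[
\int_{\mathcal A}\exp\Big(\frac1N\sum_{i\ne j}J^\circ(x_i,x_j)\Big)\br_N\le2 .
\]
\end{lemma}

\begin{proof}
For $S\subset\{1,\dots,N\}$ let $g_S(y)=\frac1N\sum_{i\in S}J^\circ(x_i,y)$. The exponent is the average of $4\sum_{j\notin S}g_S(x_j)$ over all subsets $S$. By Jensen's inequality it suffices to treat one $S$.

The set $\mathcal A$ is contained in $\{\int e^{8|g_S|}\br\le\beta\}$, a condition that involves only $(x_i)_{i\in S}$. Under this condition, since $\int g_S\br=0$,
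\[
\int e^{4g_S}\br\le1+8\int g_S^2e^{4|g_S|}\br\le\exp\big(8\sqrt\beta\,\|g_S\|_{L^4(\br)}^2\big).
\]
Integrating in the variables $x_j$, $j\notin S$, we are left to bound $\E\exp(8\sqrt\beta N\|g_S\|_4^2)$, where the $x_i$ are independent with law $\br$.

For $m\ge2$, symmetrization followed by the inequalities of Minkowski and Khintchine gives
\[
\E\|g_S\|_4^{2m}\le\Big(\frac{8m}{N^2}\Big)^m\,\E\Big\|\sum_{i\in S}J^\circ(x_i,\cdot)^2\Big\|_2^m\le\Big(\frac{8m\kappa^2}N\Big)^m .
\]
Hence $\E(N\|g_S\|_4^2)^m\le(16m\kappa^2)^m$ for all $m\ge1$. The exponential moment is then at most $\sum_{m\ge0}(128e\sqrt\beta\kappa^2)^m\le2$.
\end{proof}

\begin{lemma}\label{lem:mom}
One can fix $\eta>0$ with $\|\br\|_{L^\infty}|B(0,3\eta)|\le\delta/4$, and then $c_0>0$, such that
\[
\int_De^{4|\cW|}\br_N\le C,\qquad\int_De^{c_0\Psi}M\le C .
\]
\end{lemma}

\begin{proof}
Take $J=\pm2W(x-y)$. As $\eta\to0$, both $\|\bar J\|_\infty$ and $\kappa$ tend to $0$, so we may assume $|J^\circ-J|\le1$. Let $X\in D$. For each $y$, fewer than $\delta N$ of the numbers $W(y-x_i)$ are nonzero. By convexity,
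\[
\exp\Big(\frac{16}N\sum_i|W(y-x_i)|\Big)\le1+\frac1{\delta N}\sum_i\big(e^{16\delta|W(y-x_i)|}-1\big).
\]
Our choice of $\delta$ gives $e^{16\delta|W(x)|}-1\le|x|^{-1/2}\one_{|x|\le\eta}$. So for small $\eta$ the right-hand side has integral at most $2$ against $\br$. Lemma~\ref{lem:dec} thus applies with $\mathcal A=D$ and $\beta=2e^8$, once $\eta$ is small enough. With \eqref{center}, this proves the first bound.

Now $\eta$ is fixed. The kernel $J_u$ is bounded because $u$ is Lipschitz. Lemma~\ref{lem:dec} with $\mathcal A=\X^N$ gives $\int e^{c|\cQ[J_u]|}\br_N\le C$ for small $c$.

Under $\br_N$ and given $x_i$, the vector $b_i$ is, up to $O(1/N)$, an average of independent, centered and bounded vectors. By the inequalities of Jensen and Hoeffding, for small $c$,
\[
\int e^{c|\mathbf b|^2}\br_N\le\frac1N\sum_i\int e^{cN|b_i|^2}\br_N\le C.
\]
Since $M=\br_Ne^{-\cW}$, H\"older's inequality gives the second bound.
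\end{proof}

\subsection{The global bound and the exit time}

Let $h_0=\rho_N(0)/\br_N(0)$, and let $h_t=\rho^D(t)/\br_N(t)$ for $t>0$. In this subsection, norms are taken with respect to $\br_N(t)$. The use of a time-dependent exponent goes back to Gross \cite{Gr}. Here the exponent decreases, and its variation pays for $\Psi$.

\begin{proposition}\label{prop:glob}
For each $p_0\in(1,2]$ there is $p_1\in(1,p_0)$ such that, for every initial law,
\[
\sup_{t\le T}\|h_t\|_{p_1}\le C\|h_0\|_{p_0},\qquad\PP(\tau\le T)\le Ce^{-cN}\|h_0\|_{p_0}.
\]
\end{proposition}

\begin{proof}
By monotone convergence, it suffices to prove the first bound in the setting of Proposition~\ref{prop:evol}, with $h_t$ replaced by $fe^{-\cW}$. We may assume $Y>0$, since $g$ stays zero once it vanishes. Define $p(t)$ by
\[
p(0)=\frac{1+p_0}2,\qquad1-\frac1{p(t)}=\Big(1-\frac1{p(0)}\Big)e^{-t/c_0},
\]
so that $\dot p/p^2=-(p-1)/(c_0p)$. Let $\pi$ be the probability density $f^pM/Y$ on $O$. Proposition~\ref{prop:evol}, the variational formula for the entropy and Lemma~\ref{lem:mom} give
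\[
\frac d{dt}\frac{\log Y}p\le\frac{p-1}{c_0p}\Big(c_0\int\Psi\,\pi-\int\pi\log\frac\pi M\Big)\le\frac{p-1}{c_0p}\log\int_De^{c_0\Psi}M\le C .
\]
Hence $Y(t)^{1/p(t)}\le C\,Y(0)^{1/p(0)}$.

We return to the weight $\br_N$ by H\"older's inequality. With $p=p(0)$,
\[
Y(0)\le\|h_0\|_{p_0}^{p}\Big(\int_De^{p_0\cW}\br_N\Big)^{1-p/p_0}.
\]
With $p=p(t)$ and $s=(1+p)/2$,
\[
\int h_t^s\,\br_N\le Y(t)^{s/p}\Big(\int_De^{-2s\cW}\br_N\Big)^{1-s/p}.
\]
Lemma~\ref{lem:mom} bounds both brackets. This proves the first claim, with $p_1=(1+p(T))/2$.

For the exit time, choose finitely many smooth functions $\xi_l:\X\to[0,1]$ with bounded derivatives and with two properties. First, $\int\xi_l\br(t)\le\delta/4$ for all $t\le T$. Second, every closed ball of radius $\eta$ lies in some set $\{\xi_l=1\}$. Bump functions supported in balls of radius $3\eta$ will do, together with one function supported near infinity if $\X=\R^d$.

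Let $\theta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\delta/2]$ and to $0$ on $[3\delta/4,\infty)$. Define
\[
\chi(X)=\prod_l\theta(\langle\mu_N,\xi_l\rangle),\qquad B=\{X:\max_l\langle\mu_N,\xi_l\rangle\ge\delta/2\}.
\]
Then $\chi$ is symmetric and supported in $D$. For smooth $\varphi$,
\begin{equation}\label{Lphi}
L\langle\mu_N,\varphi\rangle=\langle\mu_N,\Delta\varphi\rangle-\frac1{2N^2}\sum_{i\ne j}J^\varphi(x_i,x_j),
\end{equation}
where $J^\varphi(x,y)=\nabla V(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))$. The kernels $J^{\xi_l}$ are bounded, so
\begin{equation}\label{chi}
|1-\chi|+N|\nabla_i\chi|+|L\chi|\le C\one_B .
\end{equation}
Hoeffding's inequality gives $\int_B\br_N\le Ce^{-\delta^2N/8}$. By H\"older's inequality, for each fixed $r\in[1,p_1)$,
\begin{equation}\label{bad}
\|h_t\one_B\|_r\le Ce^{-cN}\|h_0\|_{p_0},\qquad0\le t\le T.
\end{equation}
Finally $\PP(\tau\le T)\le1-\int\chi\rho^D(T)$. We conclude by \eqref{weak} with $F=\chi$, together with \eqref{chi} and \eqref{bad}.
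\end{proof}

\subsection{From a global bound to sharp local bounds}

This subsection involves no dynamics. Let $(E,\nu)$ be a probability space. All integrals and norms refer to powers of $\nu$. For a symmetric function $h$ on $E^n$, we denote by $h_k$ its integral over the last $n-k$ variables.

For $1<r\le2$, with conjugate exponent $r'$, set
\[
\Theta(z)=(1+z^2)^{r/2}-1,\qquad[g]=\Big(\int\Theta(g)\Big)^{1/2}.
\]
The function $\Theta$ is convex, even, increasing in $r$, and comparable to $\min(z^2,|z|^r)$. We use the following elementary facts, with constants depending on $r$.
\begin{enumerate}
\item[(P1)] $\Theta(z)/z^2$ decreases in $|z|$. Hence $\sqrt\Theta$ is subadditive, $[g+g']\le[g]+[g']$, and $[ag]\le\max(1,|a|)[g]$. Also $[g]\le\|g\|_2$ and $[g]^2\le\|g\|_r^r$.
\item[(P2)] $\Theta(z)\le z\Theta'(z)$ and $\Theta'(z)^2+|\Theta'(z)|^{r'}\le C\Theta(z)$.
\item[(P3)] $\Theta(z+y)\le\Theta(z)+\Theta'(z)y+C\Theta(y)$. Hence $[\sum g_i]^2\le C\sum[g_i]^2$ for independent centered $g_i$.
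\item[(P4)] For $a,\eps>0$, $\Theta(az)\le a^r|z|^r\le a^r(\eps+C_\eps\Theta(z))$.
\item[(P5)] For a probability density $h$, $[h-1]^2$ is comparable to $\int h^r-1$.
\end{enumerate}
We also use Rosenthal's inequality. For $q\ge2$ and independent centered $g_i$ with values in a Hilbert space \cite{Pi},
\begin{equation}\label{Ros}
\E\Big\|\sum g_i\Big\|^q\le C_q\Big(\sum\E\|g_i\|^2\Big)^{q/2}+C_q\sum\E\|g_i\|^q .
\end{equation}

\begin{theorem}\label{thm:static}
Let $1<p\le2$. Set $s=(1+p)/2$ and define $r\in(1,s)$ by $2/r=1+1/s$. If $h$ is a symmetric probability density on $E^N$ with $\|h\|_p\le K$, then
\[
[h_k-1]\le C\,k\Big([h_1-1]+\frac1N\Big),\qquad1\le k\le N,
\]
where $C$ depends only on $p$ and $K$.
\end{theorem}

For $L^2$ norms, the analogous bound follows from the orthogonality of the Hoeffding decomposition. The difficulty is that $p$ is close to $1$, while we want a quadratic quantity such as the entropy. The $L^p$ theory of this decomposition goes back to Bourgain \cite{Bo}. We only need its first two terms.

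\begin{lemma}\label{lem:one}
Let $1<r\le2$, and let $F\in L^r(E^n)$ be symmetric. Then $n\,[F_1-\int F]^2\le C_r(1+\|F\|_r^2)$.
\end{lemma}

\begin{proof}
Let $z=F_1-\int F$, $\psi=\Theta'(z)$ and $S=n[z]^2<\infty$. By (P2), H\"older's inequality and \eqref{Ros} with $q=r'$,
\[
S\le n\int z\psi=\int F\sum_i\Big(\psi(x_i)-\int\psi\Big)\le C\|F\|_r\big(S^{1/2}+S^{1/r'}\big).
\]
Thus $S\le C(\|F\|_r^2+\|F\|_r^r)$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $p,s,r$ be as in Theorem~\ref{thm:static}. Let $h$ be a symmetric probability density on $E^n$, $n\ge2$, with $\|h\|_p\le K$. Set $g(x,y)=h_2(x,y)-h_1(x)-h_1(y)+1$. Then for every $\eps>0$,
\[
[g]\le\frac{C(p,K,\eps)}n+\eps\,[h_1-1].
\]
\end{lemma}

\begin{proof}
Write $w=h_1-1$. Lemma~\ref{lem:one} gives $[w]^2\le C/n$. Define
\[
a(x)=\int h(x,\cdot)^s,\qquad a_0=\int a\in[1,K^s],\qquad E_0=\{a\le2a_0\}.
\]
Apply Lemma~\ref{lem:one} to $h^s$, with the exponent $p/s$ in place of $r$. Outside $E_0$ we have $a-a_0\ge a/2\ge1$, so we obtain
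\begin{equation}\label{rare}
\nu(E_0^c)\le\int_{E_0^c}a\le\frac Cn .
\end{equation}

\emph{Step 1: one variable is fixed.} Let $I(x)=\int\Theta(h_2(x,y)-h_1(x))\,d\nu(y)$. Since $g(x,y)=h_2(x,y)-h_1(x)-w(y)$,
\begin{equation}\label{row}
\int\Theta(g(x,y))\,d\nu(y)\le2I(x)+\frac Cn .
\end{equation}
We have $h_1\le a^{1/s}$. By interpolation and the choice of $r$, we also have $\|h(x,\cdot)\|_r^2\le h_1(x)a(x)^{1/s}$. Lemma~\ref{lem:one} applied to $h(x,\cdot)$ gives
\[
I\le\frac Cn\big(1+h_1a^{1/s}\big).
\]
Thus $I\le C/n$ on $E_0$, and $I\le Ca/n$ on $E_0^c\cap\{h_1\le2\}$.

Where $h_1>2$, we apply Lemma~\ref{lem:one} to $h(x,\cdot)/h_1(x)$ instead, and use (P4):
\[
I\le h_1^r\Big(\eps+\frac{C_\eps}n\,\frac{a^{1/s}}{h_1}\Big)\le C\eps\,\Theta(w)+\frac{C_\eps}n\,a^{r/s}.
\]
On $E_0^c$ we have $a^{r/s}\le a$. Together with \eqref{rare} and \eqref{row}, these bounds give
\begin{equation}\label{off}
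\int_{E_0^c\times E}\Theta(g)\le C\eps[w]^2+\frac{C_\eps}{n^2}.
\end{equation}
By symmetry the same holds on $E\times E_0^c$.

\emph{Step 2: both variables lie in $E_0$.} Let $\psi=\Theta'(g)\one_{E_0\times E_0}$, and let $\psi^\circ$ be obtained by centering $\psi$ in each variable. Put $m=\lfloor n/2\rfloor$, $q=r'$, and
\[
S=m^2\int_{E_0\times E_0}\Theta(g)<\infty,\qquad Z=\sum_{i\le m<j\le2m}\psi^\circ(x_i,x_j).
\]
By (P2),
\[
S\le m^2\int g\psi=m^2\int h_2\psi^\circ=\int hZ\le K\|Z\|_q .
\]

Apply \eqref{Ros} first in the variables $x_i$, $i\le m$. Then apply it in the variables $x_j$, $j>m$, both for scalars and for vectors in $L^2(\nu)$. Centering is bounded on $L^2$, on $L^q$ and on $L^q_xL^2_y$, and $\psi$ is symmetric. We obtain the following standard bound (compare \cite{GLZ}):
\[
\|Z\|_q^q\le C\Big(m^2\!\int\psi^2\Big)^{q/2}+Cm\int\Big(m\int\psi^2\,d\nu(y)\Big)^{q/2}d\nu(x)+Cm^2\!\int|\psi|^q .
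\]
By (P2) and Step 1, $m\int\psi(x,y)^2d\nu(y)\le C$ for almost every $x$. The middle term is therefore at most $Cm^2\int\psi^2\le CS$, and so $\|Z\|_q^q\le C(S^{q/2}+S)$.

It follows that $S\le C(S^{1/2}+S^{1/q})$, hence $S\le C$. Adding \eqref{off} and renaming $\eps$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Let $y_j=[h_{2^j}-1]$. Suppose $2^{j+1}\le N$, and put $n=\lfloor N/2^j\rfloor$. We view $h_{n2^j}$ as a symmetric density of $n$ blocks, each in $E^{2^j}$. Its $L^p$ norm is at most $K$. By Lemma~\ref{lem:two}, the function
\[
g_j(x,y)=h_{2^{j+1}}(x,y)-h_{2^j}(x)-h_{2^j}(y)+1,\qquad x,y\in E^{2^j},
\]
satisfies $[g_j]\le C_\eps2^j/N+\eps y_j$.

Let $2^l\le N$, and split $\{1,\dots,2^l\}$ into halves repeatedly. This writes $h_{2^l}-1$ as the sum of $2^l$ independent copies of $h_1-1$ and, for each $j<l$, of $2^{l-j-1}$ independent copies of $g_j$. All these functions are centered. By (P1) and (P3), with $C_1\ge1$ depending only on $r$,
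\[
y_l\le C_12^{l/2}\Big(y_0+\sum_{j<l}2^{-j/2}\Big(C_\eps\frac{2^j}N+\eps y_j\Big)\Big).
\]
Choose $\eps=1/(6C_1)$ and $\Gamma=2C_1(1+3C_\eps)$. Since $\sum_{j<l}2^{j/2}\le3\cdot2^{l/2}$, induction gives $y_l\le\Gamma2^l(y_0+1/N)$.

By Jensen's inequality, $[h_k-1]$ is nondecreasing in $k$. This settles all $k\le N/2$. For $k>N/2$ it is enough that $[h_k-1]\le C(p,K)$.
\end{proof}

\subsection{The first marginal}

The R\'enyi divergence $\cR_r(\rho\,|\,\nu)=\frac1{r-1}\log\int(\rho/\nu)^r\nu$ is nondecreasing in $r>1$ and dominates $H(\rho\,|\,\nu)$. We now assume that $\rho_N(0)$ is symmetric and that, for some $p_0\in(1,2]$ and $C_0$,
\begin{equation}\label{H0}
\cR_{p_0}(\rho_N(0)\,|\,\br_N(0))\le C_0,\qquad\cR_{p_0}(\rho_{N,1}(0)\,|\,\br^0)\le\frac{C_0}{N^2}.
\end{equation}
Take $N$ so large that $\PP(\tau\le T)\le1/2$. Let $r$ be the exponent given by Theorem~\ref{thm:static} for $p=p_1$.

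Write $\omega=\br^0$. For a function $v$ on $\X^k$, let $[v]_\omega$ denote $[v/\omega^{\otimes k}]$ computed with $\nu=\omega$. For $k\le2$, replacing $\omega$ by $\br(t)$ changes this quantity by a bounded factor.

\begin{proposition}\label{prop:first}
Under \eqref{H0}, we have $[\hr_{N,1}(t)-\br(t)]_\omega\le C/N$ for all $t\le T$.
\end{proposition}

\begin{proof}
Let $\tilde\rho_1$ and $\tilde\rho_2$ be the first two marginals of $\chi\rho^D$. Set
\[
v=\tilde\rho_1-\br,\qquad z=\frac{N-1}N\,\tilde\rho_2-\br^{\otimes2}.
\]
By Proposition~\ref{prop:glob} and \eqref{bad}, the function $(\chi\rho^D-\hr_N)/\br_N$ has norm $O(e^{-cN})$ in $L^r(\br_N)$. So it suffices to bound $[v]_\omega$. For the same reason, \eqref{H0} and Theorem~\ref{thm:static}, applied to $\hr_N/\br_N$ with $k=2$, give
\begin{equation}\label{close}
[v(0)]_\omega\le\frac CN,\qquad[z(t)]_\omega\le C\Big([v(t)]_\omega+\frac1N\Big).
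\end{equation}

Use \eqref{weak} with $F=\chi\langle\mu_N,\varphi\rangle$, apply \eqref{Lphi}, and subtract the weak form of \eqref{MF}. This gives
\[
\frac d{dt}\int\varphi v=\int\Delta\varphi\,v-\frac12\iint J^\varphi z+\mathcal E_t(\varphi),
\]
where
\[
\mathcal E_t(\varphi)=\int\big(2\nabla\chi\cdot\nabla\langle\mu_N,\varphi\rangle+\langle\mu_N,\varphi\rangle L\chi\big)\rho^D(t).
\]
By \eqref{chi} and \eqref{bad}, $|\mathcal E_t(\varphi)|\le Ce^{-cN}\||\varphi|+|\nabla\varphi|\|_{L^{r'}(\omega)}$. For $\varphi\in C_c^\infty$ and $\varphi_s=e^{s\Delta}\varphi$, it follows that
\begin{equation}\label{duh}
\int\varphi\,v(t)=\int\varphi_t\,v(0)-\frac12\int_0^t\!\!\iint J^{\varphi_{t-s}}z(s)\,ds+\int_0^t\mathcal E_s(\varphi_{t-s})\,ds .
\end{equation}

Let $q\in\{2,r'\}$, and let $\|\cdot\|$ be the norm of $L^q(\omega)$. Since $\omega(x+y)\le e^{C|y|}\omega(x)$, we have $\|\nabla^j\varphi_s\|\le Cs^{-j/2}\|\varphi\|$ for $j\le2$ and $s\le T$. Put $\alpha=1/(4r')$. For $|y|\le1$,
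\[
\|\nabla\varphi_s(\cdot+y)-\nabla\varphi_s\|\le C\min\big(s^{-1/2},|y|/s\big)\|\varphi\|\le C|y|^{1-2\alpha}s^{\alpha-1}\|\varphi\|.
\]
Now use \eqref{HV}, the boundedness of $\omega$, and $2\alpha q\le1/2<d$. We find
\[
\|J^{\varphi_s}\|_{L^q(\omega^{\otimes2})}^q\le C\|\nabla\varphi_s\|^q+C\int_{|y|\le1}\frac{\|\nabla\varphi_s(\cdot+y)-\nabla\varphi_s\|^q}{|y|^q}\,dy\le C\big(s^{\alpha-1}\|\varphi\|\big)^q .
\]
By duality, \eqref{duh} can therefore be written as
\[
\frac{v(t)}\omega=\mathcal S_t\frac{v(0)}\omega+\int_0^t(t-s)^{\alpha-1}\,\mathcal T_{t-s}\frac{z(s)}{\omega^{\otimes2}}\,ds+e(t).
\]
Here $\|e(t)\|_{L^r(\omega)}\le Ce^{-cN}$. The linear operators $\mathcal S_t$ and $\mathcal T_s$ are uniformly bounded, both between the weighted $L^2$ spaces and between the weighted $L^r$ spaces.

Any such operator satisfies $[\mathcal Tf]\le C[f]$. To see this, split $f=f\one_{|f|\le1}+f\one_{|f|>1}$ and use (P1). Jensen's inequality in time and \eqref{close} now give
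\[
[v(t)]_\omega^2\le\frac C{N^2}+C\int_0^t(t-s)^{\alpha-1}[v(s)]_\omega^2\,ds .
\]
The left-hand side is bounded on $[0,T]$ by Proposition~\ref{prop:glob}. The singular Gronwall lemma concludes the proof.
\end{proof}

\section{A general result}\label{sec:gen}

\begin{theorem}\label{thm:main}
Let $\X=\Pi^d$ or $\R^d$, let $\sigma>0$, and let $V$ satisfy \eqref{HV}. Let $\br$ solve \eqref{MF} and satisfy \eqref{Hrho}. Let $\rho_N(0)$ be symmetric and satisfy \eqref{H0}. There are $\delta,\eta,c,C>0$, $r>1$ and $N_0$ such that the following hold for $N\ge N_0$, $1\le k\le N$ and $t\le T$.
\begin{enumerate}
\item[(i)] $\PP(\zeta_N\le T)\le\PP(\tau\le T)\le Ce^{-cN}$.
\item[(ii)] The law $\hr_N(t)$ of $X_t$ given $\{\tau>t\}$ satisfies
\[
H(\hr_{N,k}(t)\,|\,\br(t)^{\otimes k})\le\cR_r(\hr_{N,k}(t)\,|\,\br(t)^{\otimes k})\le C\,\frac{k^2}{N^2}.
\]
\item[(iii)] $\|\rho_{N,k}(t)-\br(t)^{\otimes k}\|_{L^1}\le Ck/N$.
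\item[(iv)] Suppose that $\X=\Pi^d$ and that $e^{-V/(2\sigma)}\in L^a$ for some $a>1$. Then $\zeta_N=\infty$ almost surely, and {\rm(ii)} holds with $\rho_N$ in place of $\hr_N$.
\end{enumerate}
In {\rm(i)--(iii)}, the constants depend on $V$ only through $A$.
\end{theorem}

\begin{proof}
Part (i) is contained in Proposition~\ref{prop:glob}. That proposition also bounds $\hat h=\hr_N/\br_N$ in $L^{p_1}(\br_N)$. Theorem~\ref{thm:static} with $\nu=\br(t)$, combined with Proposition~\ref{prop:first}, gives
\begin{equation}\label{final}
[\hat h_k-1]\le C\,\frac kN .
\end{equation}
By (P5) this is (ii). Part (iii) follows from Pinsker's inequality and the bound $\|\rho_N-\hr_N\|_{L^1}\le2\PP(\tau\le T)$.

For (iv), let $\gamma\in\R$. The inequality between arithmetic and geometric means gives
\[
\int G_N^\gamma\le\frac1N\sum_i\int\prod_{j\ne i}e^{-\gamma V(x_i-x_j)/2}\,dX=\Big(\int e^{-\gamma V/2}\Big)^{N-1}.
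\]
This is at most $C^N$ for $0\le\gamma\le a$, and also for negative $\gamma$ close to $0$. In particular $\Omega_N=\X^N$. The constant function $1$ has zero energy, so the process is conservative.

The semigroup is a contraction on $L^p(G_N)$. For $p>1$ close to $1$, H\"older's inequality and \eqref{H0} therefore give
\[
\int\rho_N(t)^pG_N^{1-p}\le\int\rho_N(0)^pG_N^{1-p}\le C^N .
\]
Choose $s\in(1,p)$ with $s(p-1)/(p-s)\le a$. A second use of H\"older's inequality gives $\int\rho_N(t)^s\le C^N$.

Thus $(\rho_N-\hr_N)/\br_N$ has norm at most $C^N$ in $L^s(\br_N)$, and at most $Ce^{-cN}$ in $L^1(\br_N)$. By interpolation it is exponentially small in $L^r(\br_N)$, once $r$ is decreased to a value close enough to $1$. Estimate \eqref{final} remains true for this smaller $r$, and by (P1) it transfers to $\rho_N/\br_N$.
\end{proof}

For the potential \eqref{log}, the condition in (iv) is exactly $\lambda<2d\sigma$. This proves Theorem~\ref{thm:PKS}.

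Since the $N$-particle equation is linear, we can also start from any law with small relative entropy, as in \cite[Theorem 4.1]{BJW19}.

\begin{proposition}\label{prop:ent}
Assume \eqref{HV} and \eqref{Hrho}. Let $\rho_N(0)$ be any symmetric probability density, and set $\epsilon_N=\frac1N\big(1+H(\rho_N(0)\,|\,\br_N(0))\big)$. Then for $t\le T$,
\[
\PP(\tau\le T)\le C\epsilon_N,\qquad\frac1N\int\rho^D\log\frac{\rho^D}{\br_N}\le C\epsilon_N,\qquad\|\rho_{N,k}-\br^{\otimes k}\|_{L^1}\le C\sqrt{k\,\epsilon_N}.
\]
\end{proposition}

\begin{proof}
Split the initial law according to the sets $\{h_0\le e\}$, labelled $m=0$, and $\{e^m<h_0\le e^{m+1}\}$ for $m\ge1$. Let $\pi_m$ be their probabilities. Each normalized piece has relative density at most $K_m=e^{m+1}/\pi_m$. We have $\sum m\pi_m\le N\epsilon_N$ and $\sum\pi_m\log(1/\pi_m)\le1+\sum m\pi_m$. Hence $\sum\pi_m\log K_m\le CN\epsilon_N$.

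Apply Proposition~\ref{prop:glob} to each normalized piece. Its exit probability is at most
\[
\min(1,CK_me^{-cN})\le\frac CN(1+\log K_m).
\]
Its evolution $h_t$ has mass at most $1$ and satisfies $\|h_t\|_{p_1}\le CK_m$. By Jensen's inequality, $\int h_t\log h_t\,\br_N\le C(1+\log K_m)$. Summing over $m$ and using the convexity of $z\log z$ gives the first two bounds.

The third bound is trivial unless $\epsilon_N$ is small. In that case $H(\hr_N\,|\,\br_N)\le CN\epsilon_N$, and we conclude by subadditivity of the entropy and Pinsker's inequality.
\end{proof}

The rates in Theorem~\ref{thm:main} cannot be improved.

\begin{proposition}\label{prop:sharp}
Let $\X=\Pi^d$, and let $V$ be nonconstant and satisfy \eqref{HV}. Take $\br\equiv1$ and $\rho_N(0)\equiv1$. For every $t>0$ there is $c>0$ such that, for all large $N$ and all $2\le k\le N$,
\[
\|\rho_{N,k}(t)-1\|_{L^1}\ge c\,\frac kN,\qquad H(\hr_{N,k}(t)\,|\,1)\ge c\,\frac{k^2}{N^2}.
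\]
\end{proposition}

\begin{proof}
Choose $\xi\in2\pi\mathbb Z^d\setminus\{0\}$ such that the real number $\hat V=\int Ve^{-i\xi\cdot x}dx$ is nonzero. Let $\varphi=e^{i\xi\cdot x}$ and $m=\langle\mu_N,\varphi\rangle$. The average of $J^\varphi(x,y)$ in $y$ is $|\xi|^2\hat V\varphi(x)$. So \eqref{Lphi} gives
\[
L\big(N|m|^2\big)=-2|\xi|^2(1+\hat V)\,N|m|^2+2|\xi|^2-\operatorname{Re}\big(\overline m\,\cQ[J^\varphi]\big).
\]
Under Lebesgue measure, all moments of $\sqrt N\,m$ are bounded uniformly in $N$. The same is true of $\cQ[J^\varphi]$, by Lemma~\ref{lem:dec}. By Proposition~\ref{prop:glob}, the last term therefore has integral $O(N^{-1/2})$ against $\chi\rho^D$.

Apply \eqref{weak} to $F=N\chi|m|^2$, and use \eqref{chi} and \eqref{bad}. Solving the resulting linear differential equation, we get
\[
(N-1)\int e^{i\xi\cdot(x_1-x_2)}\hr_{N,2}(t)=\int N|m|^2\,\hr_N(t)-1\ \longrightarrow\ -2|\xi|^2\hat V\int_0^te^{-2|\xi|^2(1+\hat V)s}\,ds\ne0 .
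\]
Hence $Z_k=k^{-1}|\sum_{i\le k}\varphi(x_i)|^2$ satisfies $|\int Z_k(\hat h_k-1)|\ge ck/N$.

All moments of $Z_k$ are bounded uniformly in $k$. Moreover \eqref{final} implies $\|\hat h_k-1\|_r\le Ck/N$. By H\"older's inequality,
\[
c\,\frac kN\le C\|\hat h_k-1\|_1^{1/2}\|\hat h_k-1\|_r^{1/2}\le C\|\hat h_k-1\|_1^{1/2}\Big(\frac kN\Big)^{1/2}.
\]
So $\|\hat h_k-1\|_1\ge ck/N$. Both claims follow, by Theorem~\ref{thm:main}(i) and Pinsker's inequality.
\end{proof}

\begin{remark}[Regularized systems]\label{rem:reg}
In \eqref{sys}, replace $V$ by an even mollification $V_\eps$ at scale $\eps\le1/N$, and keep $\br$ and $u$ unchanged. Then $V_\eps$ satisfies \eqref{HV} with constant $CA$. The field $\nabla(V_\eps-V)\star\br$ is $O(1/N)$ in $L^\infty$, because $\nabla V\star\br$ is Lipschitz.

This field enters the proof in two places. It is added to $b_i$ in \eqref{gradL}, which does not affect Lemma~\ref{lem:mom}. It also adds to \eqref{duh} a term bounded by $CN^{-1}\|\varphi\|_{L^2(\omega)}$. Hence (i)--(iii) hold uniformly in $\eps$. In particular (iii) holds for every weak limit of the regularized laws as $\eps\to0$, however this limit continues the dynamics after a collapse.
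\end{remark}

We end with the limits of these results. The constants depend on $T$, and we say nothing at or after the blow-up time of $\br$. Part (i) shows that the particles asymptotically survive until that time, but not that $\zeta_N$ converges to it. Assumption \eqref{Hrho} excludes initial densities that vanish somewhere. Finally, \eqref{HV} does not cover the repulsive singularities stronger than logarithmic that are allowed in \cite[Theorem 4.1]{BJW19}.

\end{document}
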